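\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb,bm,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\step}[2]{\medskip\noindent\emph{\underline{Step #1}: #2}}
\DeclareMathOperator{\LIS}{LIS}
\DeclareMathOperator{\LCL}{LCL}
\DeclareMathOperator{\LIN}{LIN}
\DeclareMathOperator{\LHS}{LHS}
\DeclareMathOperator{\Perm}{Perm}
\DeclareMathOperator{\Graph}{Graph}

\title{Scaling limits for increasing subsequences in uniform separable permutations and homogeneous sets in uniform cographs}
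\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The longest increasing subsequence of a size-$n$ sample from the Brownian separable permuton of parameter $p$ is known to have length asymptotic to $X(p)n^{\alpha(p)}$, for an explicit exponent $\alpha(p)$ and a random variable $X(p)$. We prove that the same scaling limit holds, up to a constant factor, for uniform separable permutations, where $\alpha(1/2)\approx0.815$. We also prove it for uniform permutations in standard substitution-closed classes, and for cliques and independent sets in uniform labeled or unlabeled cographs. The convergence is joint with the permuton or graphon limit, and all moments converge. This confirms conjectures of Borga, Da Silva and Gwynne and of Adhikari, Borga, Budzinski, Da Silva and S\'enizergues.

We also determine the law of $X(p)$ through a recursion for a sequence of its moments, show that it has a density, and find the exponents of both of its tails. The main tool is a maximum principle for the distribution function of the clique number of a critical branching model.
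\end{abstract}

\tableofcontents

\section{Introduction}

Uniform separable permutations and uniform cographs both have scaling limits built from a Brownian excursion. Convergence to these limits does not determine the order of magnitude of the longest increasing subsequence or of the largest clique, since these involve a vanishing fraction of the points. Both quantities are now well understood for samples drawn from the limiting objects. This paper treats the uniform models themselves.

We present the results for permutations in Section~\ref{sec:perm} and those for graphs in Section~\ref{sec:graph}. Section~\ref{sec:open} lists what remains open, and Section~\ref{sec:tech} describes the method and its sources.

\subsection{Results for permutations}\label{sec:perm}

\subsubsection{Separable permutations and their permuton limit}

A permutation is \textbf{separable} if it avoids the patterns $2413$ and $3142$. The \textbf{substitution} $\pi[\sigma_1,\dots,\sigma_d]$ is obtained by inflating the $i$-th entry of $\pi$ into a copy of $\sigma_i$. A class of permutations that contains $12$ and $21$ and is closed under substitution is determined by its \textbf{simple} permutations, namely those of size at least $4$ that are not non-trivial substitutions \cite{AA}. Let $\mathsf S$ be their generating function and $R_{\mathsf S}$ its radius of convergence. Following \cite{Univ}, we call the class \textbf{standard} if
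\begin{equation}\label{eq:standard}
R_{\mathsf S}>0\qquad\text{and}\qquad \lim_{r\uparrow R_{\mathsf S}}\mathsf S'(r)>\frac{2}{(1+R_{\mathsf S})^2}-1 .
\end{equation}
This holds whenever there are finitely many simple permutations. Separable permutations are the case $\mathsf S=0$.

A \textbf{permuton} is a probability measure on $[0,1]^2$ with uniform marginals. The rescaled diagram of a permutation $\sigma$ defines a permuton $\mu_\sigma$. Conversely, $n$ independent points drawn from a permuton $\mu$ define a permutation $\Perm(\mu,n)$. Uniform permutations in a standard class converge to the \textbf{Brownian separable permuton} $\bm\mu_p$, where $p\in(0,1)$ depends on the class and equals $1/2$ for separable permutations \cite{Sep,Univ,Maa}. We recall the law of $\Perm(\bm\mu_p,n)$ in Section~\ref{sec:blocks}. It is not uniform on separable permutations, even for $p=1/2$.

\subsubsection{Earlier work on the longest increasing subsequence}

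Write $\LIS(\sigma)$ for the maximal length of an increasing subsequence of $\sigma$. Bassino, Bouvel, Drmota, F\'eray, Gerin, Maazoun and Pierrot \cite{Lin} proved that it is $o(n)$ in probability, both for uniform separable permutations and for $\Perm(\bm\mu_p,n)$. For the latter model, Borga, Da Silva and Gwynne \cite[Theorem 1.1]{BDG} obtained lower and upper power-law bounds with exponents in $(1/2,1)$, equal to about $0.812$ and $0.975$ when $p=1/2$. Adhikari, Borga, Budzinski, Da Silva and S\'enizergues then found the exact behavior. Let $\gamma=\gamma(p)\in(1/2,1)$ and $\alpha=\alpha(p)\in(1/2,1)$ be defined by
\begin{equation}\label{eq:gamma}
p\,\frac{\Gamma(1-\gamma)^2}{\Gamma(1-2\gamma)}+1-p=0,\qquad \alpha=\frac1{2\gamma}.
\end{equation}
By the duplication formula, this agrees with the equation for $\alpha$ in \cite{ABB}.

\begin{thm}[{\cite[Theorem 1.1]{ABB}}]\label{thm:known}
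For $p\in(0,1)$, the ratio $\LIS(\Perm(\bm\mu_p,n))/n^{\alpha}$ converges almost surely to a positive and finite random variable $X=X(\bm\mu_p)$, which is a measurable function of $\bm\mu_p$.
\end{thm}

For uniform separable permutations, the exponent was conjectured to be the same in \cite[Conjecture 1.6]{BDG}, and the scaling limit in \cite[Conjecture 1.4]{ABB}. The question appears as open problem (19) in the recent survey \cite{BFW}. The authors of \cite{ABB} also ask for the law of $X$ and for its tails, and they predict that this law has a density and is different for different values of $p$.

\subsubsection{Main results}

\begin{thm}\label{thm:perm}
Let $\sigma_n$ be a uniform separable permutation of size $n$ and let $p=1/2$. More generally, let $\sigma_n$ be uniform among the permutations of size $n$ in a standard class with permuton limit $\bm\mu_p$. There is a constant $\mathfrak c\in(0,\infty)$, depending on the class, such that
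\[
\Big(\mu_{\sigma_n},\frac{\LIS(\sigma_n)}{n^{\alpha(p)}}\Big)\xrightarrow[n\to\infty]{d}\big(\bm\mu_p,\ \mathfrak c\,X(\bm\mu_p)\big).
\]
Moreover, $\sup_n\bbE\exp(\theta\LIS(\sigma_n)/n^{\alpha(p)})<\infty$ for some $\theta>0$, so all positive moments converge.
\end{thm}

Proposition~\ref{prop:systems} extends this to families with a strongly connected non-linear specification, of the kind studied in \cite{Spec}.

Our second theorem describes the limit, so it also sharpens Theorem~\ref{thm:known} for the model of \cite{BDG,ABB}. Define positive numbers $q_k$ by $q_0=1$ and
\begin{equation}\label{eq:q}
p\sum_{i=0}^kq_iq_{k-i}+(1-p)q_k^2=p\sum_{i=0}^{k-1}q_iq_{k-1-i},\qquad k\ge1 .
\end{equation}
For $i,j\ge0$ set
\[
K_{i,j}=1-p+p\,\frac{\Gamma(1+(2i-1)\gamma)\,\Gamma(1+(2j-1)\gamma)}{\Gamma(1+(2i+2j-2)\gamma)},
\]
and define
\begin{equation}\label{eq:b}
b_1=\frac1{2K_{0,1}},\qquad b_k=\frac1{2K_{0,k}}\sum_{i=1}^{k-1}K_{i,k-i}\,b_ib_{k-i}\quad(k\ge2).
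\end{equation}

\begin{thm}\label{thm:law}
Let $p\in(0,1)$ and $X=X(\bm\mu_p)$. The limits $M_p=\lim_k k^\gamma q_k$ and $\varrho_p=\lim_k b_k^{-1/k}$ exist in $(0,\infty)$, and the following assertions hold.
\begin{enumerate}[(a)]
\item We have $\bbE[X^\gamma]=\sqrt\pi\,M_p$ and
\[
\bbE\big[X^{-(2j-1)\gamma}\big]=\sqrt\pi\,(2j-1)\,j!\,b_j\,M_p^{1-2j},\qquad j\ge1 .
\]
These moments determine the law of $X$.
\item As $x\downarrow0$, we have $-\log\bbP(X<x)\sim\varrho_pM_p^2\,x^{-1/\alpha}$. In particular, different values of $p$ give different laws, even up to scaling.
\item There is $C<\infty$ such that $C^{-1}x^{1/(1-\alpha)}\le-\log\bbP(X>x)\le Cx^{1/(1-\alpha)}$ for all large $x$.
\item The law of $X$ is absolutely continuous.
\end{enumerate}
\end{thm}

\subsection{Results for cographs}\label{sec:graph}

A \textbf{cograph} is a graph built from single vertices by disjoint unions and joins. For a graph $\mathsf G$, let $\LCL(\mathsf G)$ and $\LIN(\mathsf G)$ be the maximal sizes of a clique and of an independent set. Their maximum $\LHS(\mathsf G)$ is the maximal size of a \textbf{homogeneous set}. We write $\bm W_{\mathsf G}$ for the graphon of $\mathsf G$, and $\Graph(\bm W,n)$ for the graph on $n$ vertices sampled from a graphon $\bm W$; see \cite{Lov}.

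Uniform cographs, labeled or not, converge to the \textbf{Brownian cographon} $\bm W_{1/2}$ \cite{Cog,Stu}, and their homogeneous sets have size $o(n)$ \cite{Lin}. For samples from $\bm W_p$, power-law bounds were proved in \cite{BDG}. By \cite[Theorem 1.3]{ABB}, the ratio $\LCL(\Graph(\bm W_p,n))/n^{\alpha(p)}$ converges almost surely to a measurable function $X(\bm W_p)$ of the cographon, which has the law of $X(\bm\mu_p)$. The two conjectures quoted above also cover uniform cographs, and we prove that part as well.

\begin{thm}\label{thm:graph}
Let $\mathsf G_n$ be a uniform labeled cograph, or a uniform unlabeled cograph, with $n$ vertices. Put $\alpha=\alpha(1/2)$ and $\bm W=\bm W_{1/2}$. In each case there is $\mathfrak c\in(0,\infty)$ such that
\[
\Big(\bm W_{\mathsf G_n},\frac{\LCL(\mathsf G_n)}{n^\alpha},\frac{\LIN(\mathsf G_n)}{n^\alpha}\Big)\xrightarrow[n\to\infty]{d}\big(\bm W,\ \mathfrak cX(\bm W),\ \mathfrak cX(1-\bm W)\big).
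\]
In particular, $\LHS(\mathsf G_n)/n^\alpha$ converges in law to $\mathfrak c\max\{X(\bm W),X(1-\bm W)\}$. All positive moments of the three rescaled sizes converge.
\end{thm}

\subsection{Scope and remaining questions}\label{sec:open}

The constant $\mathfrak c$ is expressed in Theorem~\ref{thm:block} through limits for which we have no closed form. Conjecture 1.4 of \cite{ABB} uses one letter for the constants of permutations and of cographs. We let the constant depend on the model, and we do not claim that these values coincide.

The problem in \cite{BFW} is posed, more generally, for any class with permuton limit $\bm\mu_p$. Our proof needs a recursive decomposition with exponential moments. It therefore does not cover arbitrary classes, nor the case of equality in \eqref{eq:standard}. We also have no closed formula for $\bbE[X]$.

\subsection{Proof techniques}\label{sec:tech}

We encode each model by a critical Galton--Watson tree conditioned on its size. Such encodings were used for these families in \cite{BBFS,Stu}. As in \cite{ABB}, we first remove the conditioning and study the recursion satisfied by the law of the clique number $L$. The idea of reading the exponent from this recursion is due to that paper, which treats binary trees with independent signs.

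The recursion is monotone, and its value at $x$ involves the tail $Q(y)=\bbP(L>y)$ only for $y\le x$. We can therefore compare $Q$ with a smooth function at a point where the two touch, and no regularity of $Q$ is needed. On smooth functions, the recursion is governed in every model by the operator
\[
\cK f=p\,(f*f)'+(1-p)f^2 .
\]
Equation \eqref{eq:gamma} says that $\cK$ annihilates $x^{-\gamma}$. Comparing $Q$ with perturbations of this power gives $Q(x)\sim Mx^{-\gamma}$ (Section~\ref{sec:tail}). Comparison with a power series solution of $\cK f=1$ then gives the joint law of $L$ and the size (Section~\ref{sec:joint}). Spine decompositions, in the manner of \cite{LPP}, let us fix the size and keep track of the permuton (Section~\ref{sec:cond}). The main theorems follow in Section~\ref{sec:final}. The results of \cite{ABB} are used only to identify the limit as a function of $\bm\mu_p$ or $\bm W_p$.

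Testing a monotone scheme against smooth functions is a classical idea \cite{BS}. Monotonicity and comparison arguments have been applied to other distributional recursions, on trees of fixed depth, in \cite{AC,Hip,CDS,Mor}.

\section{Preliminary results}

\subsection{Block models}\label{sec:blocks}

A \textbf{block} is a non-empty finite graph whose vertices are divided into $D$ \textbf{slots}, numbered $1,\dots,D$, and $W$ \textbf{atoms}. To substitute a graph into a slot is to replace the slot by that graph, joining each new vertex to all neighbors of the slot. A \textbf{permutation block} is a permutation whose entries are divided in the same way, with slots numbered from left to right. Its graph joins the increasing pairs. The two notions of substitution then agree, and increasing subsequences correspond to cliques.

Fix a law on blocks with $\bbE D=1$ and $v:=\bbE\binom D2>0$. Let $T$ be the Galton--Watson tree whose vertices carry independent blocks, with one child for each slot. It is almost surely finite. Performing all substitutions gives a graph $\mathsf G(T)$, and a permutation $\sigma(T)$ in the case of permutation blocks. Let $N\ge1$ be the total number of atoms and let $L=\LCL(\mathsf G(T))\geq 1$. Set
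\[
p=\frac1v\,\bbE[\text{number of edges joining two slots}],\qquad w=\bbE W,\qquad s=\sqrt{w/v}.
\]
The model is \textbf{regular} if $D+W$ has a finite exponential moment, $0<p<1$, and $\bbP(N=n)>0$ for all large $n$. We write $\bbP_n=\bbP(\,\cdot\mid N=n)$.

In the \textbf{binary model}, a block is a single atom with probability $1/2$. Otherwise it consists of two slots, which form an increasing pair with probability $p$. This model is regular and has $s=1$. Under $\bbP_n$, the tree is a uniform plane binary tree with independent signs, and $\sigma(T)$ and $\mathsf G(T)$ have the laws of $\Perm(\bm\mu_p,n)$ and $\Graph(\bm W_p,n)$; see \cite[Sections 1.1 and 1.2]{ABB}.

\begin{thm}\label{thm:block}
In a regular block model, $M=\lim_{x\to\infty}x^\gamma\bbP(L>x)$ exists in $(0,\infty)$. Let $M_p$ be its value in the binary model with the same $p$, and put $\mathfrak c=(M/(sM_p))^{2\alpha}$. Under $\bbP_n$,
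\[
\big(\bm W_{\mathsf G(T)},L/n^\alpha\big)\xrightarrow[n\to\infty]{d}\big(\bm W_p,\mathfrak cX(\bm W_p)\big).
\]
For permutation blocks we also have $(\mu_{\sigma(T)},L/n^\alpha)\to(\bm\mu_p,\mathfrak cX(\bm\mu_p))$ in law. Finally, $\limsup_n\bbE_n\exp(\theta L/n^\alpha)<\infty$ for some $\theta>0$.
\end{thm}

A regular model is fixed until the end of Section~\ref{sec:cond}. Constants $C$ may depend on it and may change from line to line.

\subsection{The size of the tree}

Let $G(z,y)=\bbE[z^Wy^D]$ and $y(z)=\bbE z^N$, so that $y(z)=G(z,y(z))$. At $(1,1)$ we have $G=G_y=1$, $G_z=w$ and $G_{yy}=2v$. The smooth implicit-function schema \cite[Theorem VII.3]{FS} gives
\begin{equation}\label{eq:size}
y(z)=1-s\sqrt{1-z}+O(|1-z|)\quad(z\to1,\ |z|\le1),\qquad \bbP(N=n)\sim\frac{s}{2\sqrt\pi}\,n^{-3/2}.
\end{equation}
Consequently,
\begin{equation}\label{eq:Gy}
G_y(z,y(z))=1-2vs\sqrt{1-z}+O(|1-z|).
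\end{equation}
The left-hand side is the generating function of a probability law on the integers. Since $v>0$, this law charges all large integers.

\subsection{A bilinear operator}

For $f,g$ integrable and $C^1$ on $(0,x]$, let $f*g(x)=\int_0^xf(y)g(x-y)\dd y$. Splitting the integral at $x/2$ gives
\begin{equation}\label{eq:conv}
(f*g)'(x)=f(\tfrac x2)g(\tfrac x2)+\int_0^{x/2}\big(f(y)g'(x-y)+g(y)f'(x-y)\big)\dd y .
\end{equation}
Define $\cK(f,g)=p(f*g)'+(1-p)fg$ and $\cK f=\cK(f,f)$. If $f(x)=\theta g(x/\Lambda)$, then $\cK f(x)=\theta^2\cK g(x/\Lambda)$. For $a,b<1$, the beta integral yields
\[
\cK(x^{-a},x^{-b})=K(a,b)\,x^{-a-b},\qquad K(a,b)=1-p-p\,(a+b-1)\,\mathrm B(1-a,1-b).
\]
On $(1/2,1)^2$, the function $K$ is strictly decreasing in each variable. Equation \eqref{eq:gamma} reads $K(\gamma,\gamma)=0$, that is, $(2\gamma-1)\mathrm B(1-\gamma,1-\gamma)=(1-p)/p$. It therefore has a unique solution, which is strictly decreasing in $p$. We fix some $\gamma'\in(\gamma,1)$ and note that
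\begin{equation}\label{eq:signs}
K(\gamma,\gamma')<0,\qquad K(\gamma',\gamma')<0,\qquad 2\gamma<\gamma+\gamma'<1+\gamma<3\gamma .
\end{equation}

\section{Estimates for the tail of the clique number}\label{sec:tail}

For $\lambda\ge0$ and $x\geq 0$, put
\[
Q_\lambda(x)=1-\bbE[e^{-\lambda N};L\le x],\qquad Q=Q_0,\qquad R(x)=x^\gamma Q(x).
\]
Here we show that $R$ has a positive and finite limit. The parameter $\lambda$ will be needed in Section~\ref{sec:joint}. Since $p>0$, the variable $L$ is unbounded, and so $Q_\lambda\ge Q>0$.

\subsection{The recursion at a contact point}

Given a block, let $F(x_1,\dots,x_D)$ be the maximal weight of a clique, when slot $i$ has weight $x_i\in[0,\infty]$ and each atom has weight $1$. Then $L=F(L_1,\dots,L_D)$, where the $L_i$ are the clique numbers of the subtrees of the root.

A \textbf{tail} on $[0,x]$ is a non-increasing right-continuous function $q:[0,x]\to[0,1]$. Let $\xi_1,\xi_2,\dots$ be independent variables in $[0,x]\cup\{\infty\}$ with $\bbP(\xi_i>y)=q(y)$, independent of the block. Set
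\[
\Psi_\lambda q(x)=1-\bbE\big[e^{-\lambda W};F(\xi_1,\dots,\xi_D)\le x\big].
\]
By stochastic domination, $\Psi_\lambda q(x)$ is non-decreasing in $q$. The function $Q_\lambda$ is the tail of the variable that equals $L$ with probability $e^{-\lambda N}$ and $\infty$ otherwise. The branching property therefore gives $\Psi_\lambda Q_\lambda(x)=Q_\lambda(x)$.

\begin{lem}\label{lem:contact}
Let $x\ge1$, $\lambda\in[0,1]$ and $u>0$. Let $q$ be a tail on $[0,x]$ with $q(x)=Q_\lambda(x)$, and let $f$ be integrable and $C^1$ on $(0,x]$. Assume that
\[
q=f\ \text{ and }\ |f'|\le u/x\ \text{ on }[x/4,x],\qquad q(y)\le ux/y\ \text{ on }(0,x].
\]
Put $\mathcal E=u^3+\frac ux\int_0^x(q^2+|q-f|)+\lambda(u+\lambda+1/x)$. The following hold with a constant $C$ that depends only on the model.
\begin{enumerate}[(a)]
\item If $q\ge Q_\lambda$ on $[0,x]$, then $v\cK f(x)-w\lambda\le C(\mathcal E+u/x+x^{-3})$.
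\item If $q\le Q_\lambda$ on $[0,x]$, then $v\cK f(x)-w\lambda\ge-C\mathcal E$.
\end{enumerate}
\end{lem}

\begin{proof}
By monotonicity, $\Psi_\lambda q(x)-q(x)$ is non-negative in case (a) and non-positive in case (b). It suffices to prove that
\begin{equation}\label{eq:consistency}
-C\mathcal E\le\Psi_\lambda q(x)-q(x)+v\cK f(x)-w\lambda\le C(\mathcal E+u/x+x^{-3}).
\end{equation}

\step{1}{The contribution of one or two slots.}
Write $i\sim j$ if slots $i$ and $j$ are adjacent, and let
\[
Z=\sum_i\one\{\xi_i>x\}-\sum_{i<j}\one\{\xi_i,\xi_j>x\}+\sum_{i<j,\ i\sim j}\one\{\xi_i\vee\xi_j\le x<\xi_i+\xi_j\}.
\]
Let $P=\bbP(\xi_1\vee\xi_2\le x<\xi_1+\xi_2)$. Then $\bbE Z=q(x)-vq(x)^2+vpP$. Distinguishing whether one or both variables exceed $x/2$, we find
\[
P=f(x)^2-f(x/2)^2-2\int_0^{x/2}q(y)f'(x-y)\dd y .
\]
By \eqref{eq:conv}, it follows that
\begin{equation}\label{eq:EZ}
|\bbE Z-q(x)+v\cK f(x)|\le C\,\frac ux\int_0^x|q-f| .
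\end{equation}
With $I=\frac1x\int_0^xq^2$, the Cauchy--Schwarz inequality also gives $P\le2u\sqrt I\le u^2+I$.

\step{2}{The remaining configurations.}
For $t\in\{0,1\}$, let $F^t$ be the maximal weight of a clique when slots have weights $\xi_i$ and atoms have weight $t$. Condition on the block. Let $\xi_{(1)}\ge\xi_{(2)}\ge\xi_{(3)}$ be the three largest slot weights, with missing ones set to $0$, and put $r=tW+D\xi_{(3)}$. Consider the events
\begin{itemize}
\item $E_1$: $r>x/2$;
\item $E_2$: there are distinct $i,j,k$ with $\xi_k>x$ and $\xi_i\vee\xi_j\le x<\xi_i+\xi_j$;
\item $E_3$: $\xi_{(1)}\in(x/4,x]$, and $\xi_{(1)}$ or $\xi_{(1)}+\xi_{(2)}$ lies in $(x-r,x]$.
\end{itemize}
Outside these events, $Z=\one\{F^t>x\}$. Indeed, if $\xi_{(1)}>x$, then one or two weights exceed $x$ and the last sum in $Z$ vanishes, so both sides equal $1$. If $\xi_{(1)}\le x/4$, both sides vanish. In the remaining case $\xi_{(1)}+r\le x$, so only the two heaviest slots can have weights summing to more than $x$. Let $m=\xi_{(1)}+\xi_{(2)}$ if they are adjacent, and $m=\xi_{(1)}$ otherwise. Then $m\le F^t\le m+r$ and $m\notin(x-r,x]$, so both sides equal $\one\{m>x\}$.

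Given the block, union bounds yield
\[
\bbP(E_1)\le\one\{tW>x/4\}+D^3(4Du)^3,\qquad \bbP(E_2)\le D^3u(u^2+I).
\]
For $E_3$, fix the index $i$ of the heaviest slot and condition on the other weights. Let $\zeta$ be the second largest of these. We need $\zeta\le x$, and $\xi_i$ must lie in $(x/4,x]$ and in one of two given intervals of length $tW+D\zeta$. On $(x/4,x]$, the density of $\xi_i$ is at most $u/x$. Since $\bbP(\zeta>y)\le D^2q(y)^2$, we obtain
\[
\bbP(E_3)\le2D\,\frac ux\,(tW+D^3xI).
\]
We always have $|Z-\one\{F^t>x\}|\le(1+D)^2$. Averaging over the block gives
\begin{equation}\label{eq:Ft}
|\bbP(F^t>x)-\bbE Z|\le C(u^3+uI)+Ct\,(u/x+x^{-3}).
\end{equation}
As $\bbP(F^0>x)\le\Psi_0q(x)=\bbP(F^1>x)$, the bounds \eqref{eq:EZ} and \eqref{eq:Ft} prove \eqref{eq:consistency} for $\lambda=0$.

\step{3}{The dependence on $\lambda$.}
We have $\Psi_\lambda q(x)-\Psi_0q(x)=\bbE[1-e^{-\lambda W};F^1\le x]$. This differs from $w\lambda$ by at most $C\lambda^2+\lambda\bbE[W;F^1>x]$. If $F^1>x$, then $W>x/2$ or some $\xi_i$ exceeds $x/(2D)$. Hence $\bbE[W;F^1>x]\le C(1/x+u)$, and \eqref{eq:consistency} follows.
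\end{proof}

\subsection{Upper and lower barriers}

Since $Q_\lambda$ is non-increasing and right-continuous, there are two ways to find a contact point with a continuous function $f>0$. If $Q_\lambda\le f$ on $[a,x_1]$ but not on $[a,x_2]$, where $a<x_1<x_2$, then $x=\inf\{y\ge a:Q_\lambda(y)>f(y)\}$ lies in $[x_1,x_2]$, and $Q_\lambda\le f$ on $[a,x]$ with equality at $x$. We call $x$ the \textbf{first contact}. In the other direction, $Q_\lambda/f$ is lower semicontinuous, so it attains its minimum on every compact interval.

\begin{lem}\label{lem:upper}
The function $R$ is bounded.
\end{lem}

\begin{proof}
Let $g(t)=t^{-\gamma}-t^{-\gamma'}$, and choose $t_0>1$ such that $g$ decreases on $[t_0,\infty)$. By \eqref{eq:signs}, $\cK g(t)\ge|K(\gamma,\gamma')|\,t^{-\gamma-\gamma'}$ for large $t$. For $\Lambda\ge1$ put $f(y)=g(y/\Lambda)$. Let $q=1$ on $[0,\Lambda t_0)$ and $q=f$ on $[\Lambda t_0,\infty)$.

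Suppose that $Q\le q$ on $[0,x]$ with equality at $x=\Lambda t$, where $t\ge4t_0$. Lemma~\ref{lem:contact}(a) applies with $\lambda=0$ and $u=Ct^{-\gamma}$. Because $2\gamma>1$, we have $\int_0^\infty(q^2+|q-f|)\le C\Lambda$. Thus $\cK g(t)\le Ct^{-1-\gamma}$, uniformly in $\Lambda$. This is impossible for $t\ge t_1$, where $t_1\geq 4t_0$ does not depend on $\Lambda$.

Now choose $\Lambda$ with $Q(\Lambda t_0)\le g(t_1)$. Then $Q\le q$ on $[0,\Lambda t_1]$, and there can be no first contact after that. So $Q\le q$ everywhere.
\end{proof}

The next lemma propagates a lower bound from one window of scales to all larger scales.

\begin{lem}\label{lem:lower}
For each $\eta\in(0,1)$ there is $t_\eta\ge4$ such that, for all $a\ge1$,
\[
\inf_{[a,\infty)}R\ \ge\ \frac1{1+\eta}\,\inf_{[a,at_\eta]}R .
\]
\end{lem}

\begin{proof}
Let $g(t)=t^{-\gamma}+\eta t^{-\gamma'}$. By \eqref{eq:signs}, $\cK g(t)\le-2\eta|K(\gamma,\gamma')|\,t^{-\gamma-\gamma'}$. Fix $x_1\ge a$. Let $\theta\in(0,1]$ be the minimum of $Q(y)/g(y/a)$ over $y\in[a,x_1]$, attained at $x=at$. Put $f(y)=\theta g(y/a)$ and $q(y)=f(y\vee a)$. Then $q\le Q$ on $[0,x]$, with equality at $x$.

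If $t\ge4$, Lemma~\ref{lem:contact}(b) applies with $u=C\theta t^{-\gamma}$ and $\mathcal E\le C\theta^2t^{-1-\gamma}$. After division by $\theta^2$, it gives $\cK g(t)\ge-Ct^{-1-\gamma}$. Therefore $t\le t_\eta$ for some $t_\eta$ independent of $a$ and $x_1$. Finally, $R(x_1)\ge\theta a^\gamma\ge R(x)/(1+\eta)$.
\end{proof}

\begin{lem}\label{lem:compare}
Fix $\ell\ge0$, $a\ge1$ and $0<t_1<t_2$. Let $g:(0,t_2]\to(0,\infty)$ be non-increasing and $C^1$, with $g(t)=O(t^{-\gamma})$. Put $f(y)=\Lambda^{-\gamma}g(y/\Lambda)$ and $\lambda=\ell s^{-2}\Lambda^{-2\gamma}$. The following hold for all large $\Lambda$.
\begin{enumerate}[(a)]
\item If $\cK g>\ell$ on $[t_1,t_2]$ and $Q_\lambda\le f$ on $[a,\Lambda t_1]$, then $Q_\lambda\le f$ on $[a,\Lambda t_2]$.
\item If $\ell>0$, $\cK g<\ell$ on $[t_1,t_2]$ and $Q_\lambda\ge f$ on $[a,\Lambda t_1]$, then $Q_\lambda\ge f$ on $[a,\Lambda t_2]$.
\end{enumerate}
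\end{lem}

\begin{proof}
If (a) fails, let $x$ be the first contact and put $\theta=1$. Take $q=1$ on $[0,a)$ and $q=f\wedge1$ on $[a,x]$. If (b) fails, let $\theta<1$ be the minimum of $Q_\lambda/f$ on $[a,\Lambda t_2]$, attained at $x$, and take $q(y)=\theta f(y\vee a)$.

In both cases $t=x/\Lambda\in[t_1,t_2]$. We apply Lemma~\ref{lem:contact} to $q$ and $\theta f$, with $u=C\Lambda^{-\gamma}$. The integral in $\mathcal E$ is bounded uniformly in $\Lambda$, so all error terms are $O(\Lambda^{-1-\gamma})$. On the other hand,
\[
v\cK(\theta f)(x)-w\lambda=v\Lambda^{-2\gamma}\big(\theta^2\cK g(t)-\ell\big).
\]
By continuity of $\cK g$, the bracket is bounded below by a positive constant in case (a). In case (b) it is at most $\max\{\cK g(t),0\}-\ell$, which is bounded above by a negative constant. Either way we get a contradiction for large $\Lambda$.
\end{proof}

\subsection{The asymptotics of the tail}

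\begin{prop}\label{prop:tail}
The limit $M=\lim_{x\to\infty}R(x)$ exists in $(0,\infty)$.
\end{prop}

\begin{proof}
Let $M=\limsup_{x\to\infty} R(x)$, which lies in $(0,\infty)$ by Lemmas~\ref{lem:upper} and~\ref{lem:lower}. Choose $\Lambda_n\to\infty$ with $R(\Lambda_n)\to M$. We claim that $R(t_0\Lambda_n)\to M$ for every $t_0\in(0,1)$.

Suppose not. Since $Q$ is monotone, there are $\delta\in(0,1)$ and $t_1\in(t_0,1)$ such that, along a subsequence, $R\le(1-\delta)M$ on $[t_0\Lambda_n,t_1\Lambda_n]$. Let $\varphi_1\ge0$ be smooth and non-zero, with compact support in $(t_0,t_1)$. For $t\in[t_1,1]$,
\[
\cK(t^{-\gamma},\varphi_1)(t)=-p\gamma\int\varphi_1(y)(t-y)^{-\gamma-1}\dd y<0 .
\]
Add to $\varphi_1$ a small positive multiple of $(t-t_0)_+^2$. This gives a $C^1$ function $\varphi$ that vanishes on $(0,t_0]$, has $\varphi(1)>0$, and satisfies $\cK(t^{-\gamma},\varphi)<0$ on $[t_1,1]$. Fix $\eps>0$ so small that $g=t^{-\gamma}-\eps\varphi$ is decreasing and at least $(1-\delta)t^{-\gamma}$ on $(0,1]$, and that
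\[
\cK g=-2\eps\cK(t^{-\gamma},\varphi)+\eps^2\cK\varphi>0\quad\text{on }[t_1,1].
\]
Given $M'>M$, choose $a\geq 1$ with $R\le M'$ on $[a,\infty)$. Lemma~\ref{lem:compare}(a), applied to $M'g$ with $\ell=0$ and $t_2=1$, gives $R(\Lambda_n)\le M'(1-\eps\varphi(1))$ for large $n$ in the subsequence. This is absurd when $M'$ is close to $M$, and the claim follows.

By monotonicity of $Q$, the convergence $R(t\Lambda_n)\to M$ is uniform for $t\in[1/t_\eta,1]$. Lemma~\ref{lem:lower} with $a=\Lambda_n/t_\eta$ now shows that $\liminf R\ge M/(1+\eta)$ for every $\eta\in(0,1)$.
\end{proof}

From now on we set $c=(M/s)^{1/\gamma}$.

\section{Joint estimates for the clique number and the size}\label{sec:joint}

We next compute the joint law of $L$ and $N$ at large scales. Along the way we prove the exponential bound in Theorem~\ref{thm:block}.

\subsection{A power series for the Laplace transform}

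Log-convexity of $\Gamma$ and Stirling's formula give
\begin{equation}\label{eq:Kij}
1-p\le K_{i,j}\le1\quad(i,j\ge1),\qquad1\le K_{0,k}\le Ck\quad(k\ge1).
\end{equation}
By \eqref{eq:b}, the $b_k$ are thus positive and at most the coefficients of $1-\sqrt{1-z}$. In particular $b_k\le1$, and we may define
\[
\Phi(t)=t^{-\gamma}+\sum_{j\ge1}(-1)^{j-1}b_j\,t^{(2j-1)\gamma},\qquad0<t<1 .
\]
By \eqref{eq:conv}, the operator $\cK$ can be applied term by term. We have $K_{i,j}=K((1-2i)\gamma,(1-2j)\gamma)$ and $K_{0,0}=0$, so \eqref{eq:b} says exactly that $\cK\Phi=1$. Fix $t_*\in(0,1)$ such that $\Phi$ is positive and decreasing on $(0,t_*]$.

\begin{lem}\label{lem:laplace}
For $t\in(0,t_*]$, we have $\lambda^{-1/2}Q_\lambda(c\lambda^{-\alpha}t)\to s\Phi(t)$ as $\lambda\downarrow0$.
\end{lem}

\begin{proof}
Put $\Lambda=c\lambda^{-\alpha}$. Then $s\sqrt\lambda=M\Lambda^{-\gamma}$, which corresponds to $\ell=M^2$ in Lemma~\ref{lem:compare}. By \eqref{eq:size}, $Q\le Q_\lambda\le Q+C\Lambda^{-\gamma}$. Fix $\eta\in(0,1)$. By Proposition~\ref{prop:tail}, and since $\Phi(t)\sim t^{-\gamma}$ at $0$, we can choose $a$ large and $t_1$ small so that
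\[
(1-\eta)M\Lambda^{-\gamma}\Phi(y/\Lambda)\le Q_\lambda(y)\le(1+\eta)M\Lambda^{-\gamma}\Phi(y/\Lambda),\qquad y\in[a,\Lambda t_1].
\]
We have $\cK((1\pm\eta)M\Phi)=(1\pm\eta)^2\ell$. Lemma~\ref{lem:compare} therefore extends both bounds to $[a,\Lambda t_*]$ for large $\Lambda$.
\end{proof}

\subsection{Exponential moments}

\begin{lem}\label{lem:exp}
There is $\theta>0$ such that, for all large $n$ and all $\eps\in(0,1]$,
\begin{equation}\label{eq:exp}
\bbE\big[e^{\theta L/n^\alpha-N/n}\big]\le1\qquad\text{and}\qquad\bbE\big[e^{-N/n}(e^{\eps\theta L/n^\alpha}-1)\big]\le\frac{2s\eps}{\sqrt n}.
\end{equation}
\end{lem}

\begin{proof}
The second bound follows from the first, by convexity and \eqref{eq:size}. Fix $\eps_0\in(0,1)$ with $\bbE e^{2\eps_0(D+W)}<\infty$. Let $x=\kappa n^\alpha$ and $\beta=\theta n^{-\alpha}$. We will choose $\kappa\geq1$ large, and then $\theta\le\eps_0/\kappa$ small. Put $V=e^{\beta L-N/n}$, $\delta=s/(4\sqrt n)$, and
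\[
a=\bbE[V;L\le x],\qquad h_k=\bbE[V;L>x,\ T\text{ has height less than }k].
\]
Lemma~\ref{lem:upper} gives $a\le\bbE e^{-N/n}+2\beta\,\bbE[L\wedge x]\le\bbE e^{-N/n}+C\theta\kappa^{1-\gamma}n^{-1/2}$. By \eqref{eq:size}, we thus have $a\le1-2\delta$ when $\theta$ is small and $n$ is large.

Consider the event $E=\{\max_iL_i\le x<L\}$ at the root. Its probability is
\[
Q(x)-1+\bbE(1-Q(x))^D\le vQ(x)^2.
\]
On $E$ we have $V\le e^{\eps_0(D+W)}$. Moreover, on $E$ we have $L\le3x$, hence $V\le e^3$, unless $W>x$ or two of the $L_i$ exceed $x/D$. By Lemma~\ref{lem:upper}, it follows that $\bbE[V;E]\le C_1x^{-2\gamma}=C_1\kappa^{-2\gamma}/n$, where $C_1$ depends only on the model. Choose $\kappa$ so that this is at most $v\delta^2$.

Let $H(y)=\bbE[e^{\beta W}y^D]$. The inequality $L\le W+\sum_iL_i$ gives
\[
h_{k+1}\le H(a+h_k)-H(a)+v\delta^2 .
\]
Since $\alpha>1/2$, we have $\beta=o(\delta)$, and so $H'(1-\delta)=1-2v\delta+o(\delta)\le1-v\delta$. Therefore $h_k\le\delta$ implies $h_{k+1}\le(1-v\delta)\delta+v\delta^2=\delta$. As $h_0=0$, we conclude that $\bbE V\le a+\delta\le1$.
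\end{proof}

\begin{prop}\label{prop:exp}
There is $\theta'>0$ such that $\limsup_n\bbE_n\exp(\theta'L/n^\alpha)<\infty$.
\end{prop}

\begin{proof}
Let $\beta=\eps\theta n^{-\alpha}$, $\hat y(z)=\bbE[e^{\beta L}z^N]$ and $\hat G(z,y)=G(e^\beta z,y)$. Write $\preceq$ for coefficientwise inequality, and evaluate all derivatives of $\hat G$ at $(z,\hat y(z))$. From $L\le W+\sum_iL_i$ we get $\hat y\preceq\hat G(z,\hat y)$. The constant term of $\hat G_y$ is less than $1$, so $(1-\hat G_y)^{-1}$ has non-negative coefficients. Differentiating twice, we obtain
\begin{equation}\label{eq:second}
\hat y'\preceq P:=\frac{\hat G_z}{1-\hat G_y},\qquad\hat y''\preceq\frac{\hat G_{zz}+2\hat G_{zy}P+\hat G_{yy}P^2}{1-\hat G_y}.
\end{equation}
By \eqref{eq:Gy} and the remark following it, $|1-G_y(z,y(z))|\ge c_0|1-z|^{1/2}$ on the closed unit disc, for some $c_0>0$. On the disc $|z|\le e^{-1/n}$, the bounds \eqref{eq:exp} give $|\hat y|\le1$ and $|\hat y-y|\le2s\eps/\sqrt n$, while $|1-z|\ge1/(2n)$. For a small fixed $\eps$ and large $n$, we deduce that $|1-\hat G_y|\ge\frac{c_0}2|1-z|^{1/2}$ on this disc.

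The last expression in \eqref{eq:second} is thus analytic inside this disc, continuous up to its boundary, and $O(|1-z|^{-3/2})$. Cauchy's formula on $|z|=e^{-1/n}$ yields $n(n-1)\bbE[e^{\beta L};N=n]\le C\sqrt n$. It remains to divide by $\bbP(N=n)$ and use \eqref{eq:size}.
\end{proof}

\subsection{The limiting measure}

Let $\nu_n$ be $\sqrt n/s$ times the law of $(L/(cn^\alpha),N/n)$. We use coordinates $(x,m)$ on $[0,\infty)^2$.

\begin{prop}\label{prop:nu}
There is a random variable $Y\in(0,\infty)$, whose law depends only on $p$, such that
\begin{equation}\label{eq:nu}
\int\psi\dd\nu_n\longrightarrow\int\psi\dd\nu:=\int_0^\infty\bbE\,\psi(m^\alpha Y,m)\,\frac{\mathrm dm}{2\sqrt\pi\,m^{3/2}}
\end{equation}
for every bounded continuous $\psi$ that vanishes near the origin. Moreover,
\begin{equation}\label{eq:moments}
\bbE Y^\gamma=\sqrt\pi,\qquad\bbE Y^{-(2j-1)\gamma}=\sqrt\pi\,(2j-1)\,j!\,b_j\quad(j\ge1).
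\end{equation}
\end{prop}

\begin{proof}
By Proposition~\ref{prop:tail} and \eqref{eq:size}, we have $\nu_n(x>r)\to r^{-\gamma}$ and $\nu_n(m>r)\to(\pi r)^{-1/2}$ for $r>0$. So every subsequence has a further subsequence converging in the stated sense to a measure $\nu$ on $[0,\infty)^2\setminus\{0\}$ with these marginal tails.

Note that $Q_\lambda(y)-Q(y)=\bbE[1-e^{-\lambda N};L\le y]$, and that $\int_{\{m\le\eps\}}m\dd\nu_n\le C\sqrt\eps$. Lemma~\ref{lem:laplace} with $\lambda=\ell/n$ therefore gives
\begin{equation}\label{eq:levy}
\int(1-e^{-\ell m})\one\{x\le r\}\dd\nu=\sum_{j\ge1}(-1)^{j-1}b_j\,\ell^jr^{(2j-1)\gamma}\qquad\text{if }\ell^\alpha r<t_* .
\end{equation}
The left-hand side is analytic in $\ell>0$, so \eqref{eq:levy} determines $\nu$ on $\{m>0\}$. Letting $r\downarrow0$ shows that $\nu(x=0)=0$. Applying \eqref{eq:exp} with $\lceil\delta n\rceil$ in place of $n$, we get
\[
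\nu(x>r,\ m<\delta)\le\frac{C\delta^{-1/2}}{\exp(\theta cr\delta^{-\alpha})-1}\xrightarrow[\delta\to0]{}0 .
\]
Hence $\nu(m=0)=0$. Thus $\nu$ is unique and depends only on $p$.

By \eqref{eq:levy}, the image of $\nu$ under $(x,m)\mapsto(a^\alpha x,am)$ is $\sqrt a\,\nu$ for every $a>0$. It follows that $\nu$ is a product measure in the coordinates $(x/m^\alpha,m)$, which is \eqref{eq:nu}. The identity $\nu(x>1)=1$ now reads $\bbE Y^\gamma=\sqrt\pi$. Finally, differentiate \eqref{eq:levy} $j$ times in $\ell$, with $r=1$, and let $\ell\downarrow0$. By monotone convergence,
\[
j!\,b_j=\int m^j\one\{x\le1\}\dd\nu=\bbE\int_0^{Y^{-2\gamma}}\frac{m^{j-3/2}}{2\sqrt\pi}\dd m=\frac{\bbE Y^{-(2j-1)\gamma}}{(2j-1)\sqrt\pi}.\qedhere
\]
\end{proof}

\section{Scaling limit for conditioned block models}\label{sec:cond}

Proposition~\ref{prop:nu} averages over sizes and ignores the shape of the tree. We now remove both limitations and finish the proof of Theorem~\ref{thm:block}.

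\subsection{Spines}

A \textbf{step} is a block sampled from the law biased by $D$, with one uniformly chosen slot left open and independent copies of $T$ in the other slots. A \textbf{spine} of length $h\ge0$ consists of $h$ independent steps, each substituted into the open slot of the previous one. Since $\bbE D=1$, summing over the vertices of $T$ at height $h$ amounts, in expectation, to placing an independent copy of $T$ at the end of a spine of length $h$.

Let $S_h$ be the number of atoms in the spine. Let $B_h$ be the maximal size of a clique of these atoms, and $A_h\le B_h$ the maximal size of a clique of atoms adjacent to the open slot. If a graph with clique number $x$ is put in the open slot, the resulting clique number is $\max\{x+A_h,B_h\}$. In terms of the variables of the individual steps,
\[
S_h=\sum_{i\le h}S^{(i)},\qquad A_h=\sum_{i\le h}A^{(i)},\qquad B_h=\max_{i\le h}\big(A_{i-1}+B^{(i)}\big).
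\]
The generating function of $S_1$ is \eqref{eq:Gy}. Write $\Xi^n_h=(A_h/(cn^\alpha),B_h/(cn^\alpha),S_h/n)$ and $h_n(t)=\lfloor t\sqrt n/(2vs)\rfloor$.

\begin{lem}\label{lem:spine}
The following limits hold, and their laws depend only on $p$.
\begin{enumerate}[(a)]
\item For $t>0$, the vector $\Xi^n_{h_n(t)}$ converges in law to $(t^{2\alpha}\mathcal A,t^{2\alpha}\mathcal B,t^2\mathcal S)$, where $0\le\mathcal A\le\mathcal B<\infty$, $\mathcal B>0$ and $\bbE e^{-\ell\mathcal S}=e^{-\sqrt\ell}$.
\item There is a pair $(A',B')$ with $A'\geq0$ and $B'>0$ such that, for bounded continuous $\psi$,
\[
\frac{2vs}{\sqrt n}\sum_{h\ge0}\bbE\big[e^{-S_h/n}\psi(\Xi_h^n)\big]\longrightarrow\bbE\,\psi(\mathfrak g^\alpha A',\mathfrak g^\alpha B',\mathfrak g),
\]
where $\mathfrak g$ is a $\mathrm{Gamma}(1/2)$ variable independent of $(A',B')$.
\end{enumerate}
\end{lem}

\begin{proof}
A step has on average $2v$ filled slots, of which $2vp$ are adjacent to the open one. Condition on its block, and call a subtree large if its clique number exceeds $\eps n^\alpha$ or its size exceeds $\eps n$. Two subtrees are large with probability $O(1/n)$. If only the $j$-th is large, then $(A_1,B_1,S_1)$ equals $(L_j,L_j,N_j)$ or $(0,L_j,N_j)$, according to whether slot $j$ is adjacent to the open slot, up to an error that is $O(D\eps)+o(1)$ after rescaling. We apply Proposition~\ref{prop:nu} and let $\eps\downarrow0$. For bounded Lipschitz $\psi$ vanishing near the origin, this gives
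\[
\frac{\sqrt n}{2vs}\,\bbE\,\psi(\Xi^n_1)\longrightarrow\int\psi\dd\Pi:=\int\big(p\,\psi(x,x,m)+(1-p)\,\psi(0,x,m)\big)\dd\nu .
\]
Averaging over the block is justified because, by a union bound, the conditional expectation of $\sqrt n\,|\psi(\Xi^n_1)|$ is at most $C_\psi(1+D+W)^2$. The same union bound gives $\bbP(B_1>x)\le Cx^{-\gamma}$ and $\bbP(S_1>x)\le Cx^{-1/2}$.

It follows that the rescaled steps, indexed by rescaled time, converge to a Poisson point process $(r,a_r,b_r,m_r)$ of intensity $\mathrm dr\otimes\Pi$. Deleting some steps changes $A_h$ and $B_h$ by at most the sum of their $B^{(i)}$. By the two tail bounds, deleting all steps with $B^{(i)}\le\eps n^\alpha$ and $S^{(i)}\le\eps n$ changes $\Xi^n_{h_n(t)}$ by at most $Ct(\eps^{1-\gamma}+\eps^{1/2})$ in mean. The same holds for the Poisson process. Hence $\Xi^n_{h_n(t)}$ converges in law to
\[
\Big(\sum_{r\le t}a_r,\ \ \sup_{r\le t}\Big(b_r+\sum_{r'<r}a_{r'}\Big),\ \ \sum_{r\le t}m_r\Big).
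\]
The form \eqref{eq:nu} of $\nu$ gives the scaling in $t$ and the other claims in (a).

By \eqref{eq:Gy}, $\bbE e^{-S_h/n}\le e^{-vsh/\sqrt n}$ for large $n$. By dominated convergence, the sum in (b) tends to
\[
\int_0^\infty\bbE\big[e^{-t^2\mathcal S}\psi(t^{2\alpha}\mathcal A,t^{2\alpha}\mathcal B,t^2\mathcal S)\big]\dd t,
\]
which equals $1$ when $\psi=1$. The substitution $m=t^2\mathcal S$ gives (b), where $(A',B')$ has the law of $(\mathcal A,\mathcal B)/\mathcal S^\alpha$ biased by $\mathcal S^{-1/2}$.
\end{proof}

\subsection{Sampling atoms and fixing the size}

Call a set of $k$ atoms \textbf{generic} if the vertices of $T$ carrying them are distinct, none is an ancestor of another, and the subtree they span has only binary branchings. Such a set determines a plane binary tree $\bt$ with $k$ leaves. We sign each node $\oplus$ or $\ominus$ according to whether the two slots used there are adjacent. The signed tree determines the induced subgraph, and also the induced pattern in the case of permutation blocks. Let $\tau_k$ be the signed tree of a uniform set of $k$ atoms, with a cemetery value if the set is not generic.

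We add an edge below the root of $\bt$, so that it has $2k-1$ edges. Given pairs $(a_e,b_e)$ on the edges, define $L_\bt((a_e,b_e)_e)$ as follows. Start with $0$ at each leaf and move towards the root. Apply $x\mapsto\max\{x+a_e,b_e\}$ along each edge $e$, take sums at $\oplus$ nodes, and take maxima at $\ominus$ nodes.

Let $\mathbf T_k$ be a uniform plane binary tree with $k$ leaves, with independent signs equal to $\oplus$ with probability $p$. Independently, let $(\Delta_e)$ be a $\mathrm{Dirichlet}(\frac12,\dots,\frac12)$ vector, and let $(A'_e,B'_e)$ be independent copies of $(A',B')$. Set
\begin{equation}\label{eq:Yk}
Y_k=L_{\mathbf T_k}\big((\Delta_e^\alpha A'_e,\Delta_e^\alpha B'_e)_e\big).
\end{equation}

\begin{prop}\label{prop:cond}
For every $k\ge1$, the pair $(L/(cn^\alpha),\tau_k)$ under $\bbP_n$ converges in law to $(Y_k,\mathbf T_k)$. Moreover, $Y_k$ has the law of $Y$.
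\end{prop}

\begin{proof}
Fix a signed tree $\bt$ and a compactly supported Lipschitz function $\varphi$ on $[0,\infty)$. Put
\[
J(n)=\bbE_n[\varphi(L/(cn^\alpha));\tau_k=\bt],\qquad J_*=\bbE[\varphi(Y_k);\mathbf T_k=\bt].
\]
The proposed limit has total mass one, so the first assertion reduces to $J(n)\to J_*$. The second then follows by comparison with \eqref{eq:nu}.

\step{1}{Convergence on average.}
Given a generic set with tree $\bt$, cut $T$ at the $k$ vertices carrying the atoms and at the $k-1$ branching vertices. This leaves one spine for each edge of $\bt$. It also leaves $2k-1$ further pieces, each made of the block at a cut vertex and the subtrees in its unused slots.

When we sum over generic sets and take expectations, all these parts become independent, and the length of each spine is summed over $h\ge0$. A piece at a leaf has total weight $w$. A piece at a node has total weight $vp$ or $v(1-p)$, according to its sign. After normalization, the laws of these pieces do not depend on $n$, so they contain a tight number of atoms. If we delete those atoms, the clique number becomes $L_\bt$ evaluated at the pairs $(A_h,B_h)$ of the spines.

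Now apply Lemma~\ref{lem:spine}(b) to each spine. The sum $\mathfrak g_k$ of $2k-1$ independent $\mathrm{Gamma}(1/2)$ variables is $\mathrm{Gamma}(k-\frac12)$, and it is independent of their proportions, which are Dirichlet. For continuous $\chi$ with compact support in $(0,\infty)$, we obtain
\[
n^{\frac12-k}\,\bbE\Big[\binom Nke^{-N/n}\chi(N/n)J(N)\Big]\longrightarrow\frac{w^kv^{k-1}}{(2vs)^{2k-1}}\,\mathrm{Cat}_{k-1}\,J_*\,\bbE\chi(\mathfrak g_k)=\frac{s\,\Gamma(k-\frac12)}{2\sqrt\pi\,k!}\,J_*\,\bbE\chi(\mathfrak g_k),
\]
where the Catalan number $\mathrm{Cat}_{k-1}$ counts plane binary trees with $k$ leaves. We insert \eqref{eq:size} and absorb the factor $r^{k-3/2}e^{-r}$ into $\chi(r)$. The result is
\begin{equation}\label{eq:cesaro}
\frac1n\sum_m\chi(m/n)J(m)\longrightarrow J_*\int_0^\infty\chi(r)\dd r .
\end{equation}
Since $J$ is bounded, this remains true for bounded piecewise continuous $\chi$ with compact support in $(0,\infty)$.

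\step{2}{Removing a short spine.}
Fix $t>0$ and let $h=h_n(t)$. Under $\bbP_n$, let $E$ be the event that some vertex at height $h$ is the root of a subtree $T'$ with more than $n/2$ atoms. There is at most one such vertex. For bounded $f_1$ and $f_2$, we therefore have
\begin{equation}\label{eq:split}
\bbE_n[f_1(\text{spine})f_2(T');E]=\sum_{n/2<m\le n}\bbE[f_1;S_h=n-m]\,\frac{\bbP(N=m)}{\bbP(N=n)}\,\bbE_m[f_2(T)].
\end{equation}
The ratio is uniformly asymptotic to $(m/n)^{-3/2}$, and in particular it is bounded.

The law of $S_1$ has span one, and $S_h/n$ converges in law to the stable variable $t^2\mathcal S$. Let $g_t$ be the continuous density of this variable. Gnedenko's local limit theorem \cite[\S50]{GK} states that $\sup_j|n\bbP(S_h=j)-g_t(j/n)|\to0$. Hence
\[
\bbP_n(E)\longrightarrow\kappa_t:=\int_0^{1/2}g_t(r)(1-r)^{-3/2}\dd r,
\]
and $\kappa_t\to1$ as $t\downarrow0$. Let $L',N',\tau_k'$ be the variables associated with $T'$. By \eqref{eq:cesaro} and \eqref{eq:split},
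\begin{equation}\label{eq:prime}
\bbE_n\big[\varphi(L'/(cN'^\alpha));\tau'_k=\bt,\ E\big]\longrightarrow\kappa_tJ_* .
\end{equation}

On $E$ we have $L'\le L\le L'+B_h$ and $N'=n-S_h$. A uniform set of $k$ atoms lies in $T'$ with probability at least $1-kS_h/n$, and it is then uniform there. Using \eqref{eq:split} with $f_2=1$, we see that $J(n)$ differs from the left-hand side of \eqref{eq:prime} by at most
\[
C\,\bbP_n(E^c)+C\,\bbE\big[1\wedge(B_h/n^\alpha+S_h/n)\big],
\]
where $C$ does not depend on $t$. By Lemma~\ref{lem:spine}(a), this bound tends to $0$ when $n\to\infty$ and then $t\downarrow0$. Thus $J(n)\to J_*$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:block}]
The existence of $M$ and the exponential bound are Propositions~\ref{prop:tail} and~\ref{prop:exp}. Consider permutation blocks. The space of permutons is compact, so the pairs $(\mu_{\sigma(T)},L/(cn^\alpha))$ under $\bbP_n$ are tight. Let $(\mu,Y')$ be a subsequential limit.

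Pattern densities are continuous functions of the permuton, and those of $\sigma(T)$ and $\mu_{\sigma(T)}$ differ by $O(1/n)$; see \cite[Section 2]{Univ}. Proposition~\ref{prop:cond} therefore determines the law of $(\Perm(\mu,k),Y')$ for every $k$, in terms of $p$ alone. As $k\to\infty$, the permuton of $\Perm(\mu,k)$ tends to $\mu$ in probability. So the law of $(\mu,Y')$ depends neither on the subsequence nor on the model with parameter $p$.

In the binary model $c=M_p^{2\alpha}$, and Theorem~\ref{thm:known} identifies this law as that of $(\bm\mu_p,M_p^{-2\alpha}X(\bm\mu_p))$. This proves the claim for permutations. The proof for graphs is identical, with subgraph densities \cite{Lov} in place of pattern densities and \cite[Theorem 1.3]{ABB} in place of Theorem~\ref{thm:known}.
\end{proof}

\section{Proofs of the main results}\label{sec:final}

\subsection{Uniform permutations and cographs}

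We first reduce recursive specifications to block models, by the classical device of observing a multitype tree only at the vertices of one type (see for instance \cite{Mie}).

Suppose that slots carry types in $\{1,\dots,d\}$. For each type $i$, we are given a list of blocks with positive weights, which may be placed in slots of that type. Let $G_i(z,\mathbf y)$ be the generating function of this list, where $z$ marks atoms and $y_j$ marks slots of type $j$. The weight of a finite tree is the product of the weights of its blocks. The generating functions $y_i(z)$ of trees with root type $i$, counted by atoms, satisfy $y_i=G_i(z,\mathbf y)$.

\begin{prop}\label{prop:systems}
Assume the following.
\begin{enumerate}[(i)]
\item The dependency graph of the system is strongly connected. Some block has two adjacent slots, and some block has two non-adjacent slots.
\item The $y_i$ have radius of convergence $\rho\in(0,\infty)$ and are finite at $\rho$. The series $G_i$ converge in a neighborhood of $(\rho,\mathbf y(\rho))$.
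\item We have $[z^n]y_1>0$ for all large $n$.
\end{enumerate}
Then the matrix $\mathbf J=(\partial G_i/\partial y_j)$ has spectral radius $1$ at $(\rho,\mathbf y(\rho))$. Choose a tree with root type $1$ and $n$ atoms, with probability proportional to its weight. Its graph, or its permutation, has the law of a fixed regular block model under $\bbP_n$. In particular, Theorem~\ref{thm:block} applies.
\end{prop}

\begin{proof}
For $0<z<\rho$ we have $\mathbf J\mathbf y'\le\mathbf y'$ with $\mathbf y'>0$, so the spectral radius at $\rho$ is at most $1$. If it were smaller, the implicit function theorem would extend $\mathbf y$ analytically through $\rho$, contrary to Pringsheim's theorem.

Give each block of the $i$-th list a probability equal to its term in $G_i(\rho,\mathbf y(\rho))$, divided by $y_i(\rho)$. In the resulting multitype Galton--Watson tree, a finite tree with root type $1$ has probability equal to its weight times $\rho^N/y_1(\rho)$. The mean matrix is conjugate to $\mathbf J$, so it has a positive right eigenvector $\mathbf r$ with eigenvalue $1$.

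Start from a block of the first list, and keep filling the slots whose type is not $1$. Deleting a row and the matching column of an irreducible non-negative matrix strictly lowers its spectral radius. So this exploration is a subcritical branching process, and its offspring laws have exponential moments by (ii). It ends in a composite block whose slots all have type $1$ and whose number of vertices has an exponential moment.

The expected sum of $r_{\mathrm{type}}$ over the unfilled slots equals $r_1$ at every generation, and the contribution of the types other than $1$ tends to $0$. Hence the composite block has $\bbE D=1$. By (i), it has $v>0$ and $0<p<1$. With (iii), the composite blocks define the required regular model.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:perm}]
We use three types: all permutations of the class, those not of the form $12[\cdot,\cdot]$, and those not of the form $21[\cdot,\cdot]$. The substitution decomposition \cite[Proposition 2]{AA} gives a bijective specification, with unit weights and equations
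\[
y_1=z+y_2y_1+y_3y_1+\mathsf S(y_1),\qquad y_2=z+y_3y_1+\mathsf S(y_1),\qquad y_3=z+y_2y_1+\mathsf S(y_1).
\]
Conditions (i) and (iii) are clear, and the three series have a common radius $\rho$. Since $R_{\mathsf S}>0$, the implicit function theorem at the origin gives $\rho>0$. Solving the system, we find $y_2=y_3=y_1/(1+y_1)$ and $z=\psi(y_1)$, where
\[
\psi(y)=\frac{y(1-y)}{1+y}-\mathsf S(y),\qquad\psi'(y)=\frac2{(1+y)^2}-1-\mathsf S'(y).
\]
By \eqref{eq:standard}, $\psi'$ vanishes at some $\kappa\in(0,R_{\mathsf S})$. The identity $\psi'(y_1)y_1'=1$ prevents $y_1$ from reaching $\kappa$ on $[0,\rho)$. Thus $\rho\le y_1(\rho)\le\kappa<R_{\mathsf S}$, which gives (ii).

Proposition~\ref{prop:systems} now gives the theorem, with the parameter $p$ of the block model. This is the parameter of the class, by uniqueness of the permuton limit and because $\bbP(\Perm(\bm\mu_p,2)=12)=p$.
\end{proof}

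\begin{proof}[Proof of Theorem~\ref{thm:graph}]
Let type $1$ consist of the connected cographs and type $2$ of their complements. A single vertex has both types, and any larger cograph has exactly one. A larger graph of type $1$ is, in a unique way, the join of a multiset of at least two graphs of type $2$. The same holds with the types exchanged and disjoint unions in place of joins.

In the labeled case, each list contains a single atom with weight $1$. It also contains, for each $d\ge2$, the join or the union of $d$ slots of the other type, with weight $1/d!$. The trees producing a given graph on $n$ vertices then have total weight equal to its number of labelings divided by $n!$.

In the unlabeled case we use P\'olya's identity, with one variable $x_g$ for each graph $g$ of the other type:
\[
\prod_g\frac1{1-x_g}=\sum_{d\ge0}\frac1{d!}\Big(\sum_gx_g\Big)^d\cdot\exp\Big(\sum_{k\ge2}\frac1k\sum_gx_g^k\Big).
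\]
Let $r(\mathfrak m)\ge0$ be the coefficient of a multiset $\mathfrak m$ in the last exponential. Besides the single atom, we take blocks formed by the join or the union of $d$ slots and the members of $\mathfrak m$, whose vertices count as atoms. Here $d+|\mathfrak m|\ge2$, and the weight is $r(\mathfrak m)/d!$. By induction on the size, every unlabeled graph of either type receives total weight $1$.

In both cases $y_1=y_2=:U$, and
\[
G_1=z+e^{y_2}\Theta(z)-1-y_2,\qquad G_2=z+e^{y_1}\Theta(z)-1-y_1,
\]
where $\Theta=1$ in the labeled case and $\Theta(z)=\exp(\sum_{k\ge2}U(z^k)/k)$ in the unlabeled case. Cographs are encoded by plane trees without unary nodes, so $\rho>0$. The inequality $U\ge z+U^2/2$ gives $U(\rho)\le2$ and $\rho\le1/2$. Since $\Theta$ converges for $|z|<\sqrt\rho$, condition (ii) holds. Conditions (i) and (iii) are clear. Theorem~\ref{thm:block} thus applies to each of the two types. In particular, $\LCL(\mathsf G_n)/n^{\alpha(p)}$ has a bounded exponential moment on each type, with $p$ the parameter of that type.

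Let $u_n=[z^n]U$. For $n\ge2$, the cographs of size $n$ have total weight $2u_n$. For $j<n/2$, the probability that $\mathsf G_n$ has a connected component of size $n-j$ is
\[
\frac{u_{n-j}}{2u_n}\,[z^j](e^U\Theta)\xrightarrow[n\to\infty]{}\frac{\rho^j}2\,[z^j](e^U\Theta),
\]
by \eqref{eq:size}. As $\mathbf J$ has spectral radius $1$, we have $e^{U(\rho)}\Theta(\rho)=2$, so these limits sum to $1$. Hence $\mathsf G_n$ consists of a connected cograph, uniform given its size, and a tight number of other vertices. Its graphon and rescaled clique number therefore have the same joint limit $(\bm W_p,\mathfrak cX(\bm W_p))$ as for type $1$.

The law of $\mathsf G_n$ is invariant under complementation. Its expected edge density is thus $1/2$, so $p=1/2$ for type $1$, and hence also for type $2$. The same invariance shows that $(\bm W_{\mathsf G_n},\LIN(\mathsf G_n)/n^\alpha)$ converges in law to $(\bm W,\mathfrak cX(1-\bm W))$. Both rescaled sizes converge jointly with the graphon to measurable functions of its limit, so the triple converges. The exponential bounds give convergence of moments.
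\end{proof}

\subsection{The law of the limit}

\begin{proof}[Proof of Theorem~\ref{thm:law}]
In the binary model, $Q(0)=1$, and for $k\ge1$,
\[
2Q(k)=p\,\bbP(L_1+L_2>k)+(1-p)\big(2Q(k)-Q(k)^2\big).
\]
If $\hat Q(z)=\sum_kQ(k)z^k$, then $\sum_k\bbP(L_1+L_2>k)z^k=2\hat Q-(1-z)\hat Q^2$. So the numbers $Q(k)$ satisfy \eqref{eq:q}, which has at most one positive root at each step. Thus $q_k=Q(k)$, and the two definitions of $M_p$ agree. By the proof of Theorem~\ref{thm:block}, $X$ has the law of $M_p^{1/\gamma}Y$. We put $Z=Y^{-2\gamma}=Y^{-1/\alpha}$.

\step{1}{Moments.}
The formulas in (a) follow from \eqref{eq:moments}. Since $b_j\le1$, the law of $Z$ weighted by $Z^{1/2}$ has a finite exponential moment. It is therefore determined by its integer moments, and it determines the law of $X$.

\step{2}{The lower tail.}
By \eqref{eq:b} and \eqref{eq:Kij}, $b_{i+j}\ge b_ib_j/(C(i+j))$. A theorem of de Bruijn and Erd\H os \cite{dBE} states that $u_k/k$ converges in $[-\infty,\infty)$ whenever $u_{i+j}\le u_i+u_j+\phi(i+j)$, with $\phi$ positive, non-decreasing and $\sum_k\phi(k)/k^2<\infty$. Applied to $u_k=-\log b_k\ge0$, it shows that $\varrho=\varrho_p$ exists in $[1,\infty)$. Hence
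\begin{equation}\label{eq:Zmom}
\bbE Z^{j-1/2}=\big(j/(e\varrho)\big)^je^{o(j)} .
\end{equation}
In particular $\bbE e^{\varrho'Z}<\infty$ for every $\varrho'<\varrho$, so $\bbP(Z>z)\le e^{-(\varrho+o(1))z}$.

Fix $\eps\in(0,1)$. The contribution of $\{|\varrho Z/j-1|>\eps\}$ to \eqref{eq:Zmom} is at most $\bbE e^{\varrho'Z}$ times the supremum of $z^{j-1/2}e^{-\varrho'z}$ over that range. Since $te^{1-t}<1$ for $t\ne1$, this contribution is exponentially negligible when $\varrho'$ is close to $\varrho$. It follows that
\[
\bbP\big(Z\ge(1-\eps)j/\varrho\big)\ge\big(e(1+\eps)\big)^{-j}e^{o(j)} .
\]
Letting $\eps\downarrow0$, we get $-\log\bbP(Z>z)\sim\varrho z$. This is the asymptotic formula in (b). The last claim of (b) holds because $p\mapsto\alpha(p)$ is injective.

\step{3}{The upper tail.}
By \eqref{eq:exp}, \eqref{eq:nu} and Fatou's lemma, $\int e^{-m}(e^{\theta cx}-1)\dd\nu<\infty$. Given a large $y$, let $r=(\theta cy/3)^{1/(1-\alpha)}$, so that $\theta cr^\alpha y=3r$. Restricting the integral to $m\in[r,r+1]$ and $x>m^\alpha y$ gives $\bbP(Y>y)\le Ce^{-r}$.

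For the converse we use \eqref{eq:Yk}. With probability $p^{k-1}$, all signs of $\mathbf T_k$ are $\oplus$. In that case $Y_k\ge\sum_e\Delta_e^\alpha B'_e$, where the sum runs over the $k$ edges ending in a leaf. Write the $\Delta_e$ as normalized Gamma variables. By the law of large numbers, there is $c_1>0$ such that this sum exceeds $c_1k^{1-\alpha}$ with probability tending to $1$. The sum is independent of the signs, so $\bbP(Y>c_1k^{1-\alpha})\ge p^{k-1}/2$ for large $k$. This proves (c).

\step{4}{Absolute continuity.}
Take $k=2$ in \eqref{eq:Yk}, and condition on the sign and on the pairs $(A'_e,B'_e)$. Then $Y_2$ is the maximum of finitely many functions $\sum_ec_e\Delta_e^\alpha$. In each of them the coefficients $c_e$ are non-negative and not all zero, because $B'>0$. As $\alpha<1$, each such function is real-analytic and non-constant on the open simplex. Its gradient is thus non-zero almost everywhere, so the preimage of any Lebesgue null set is null. The same is then true of the maximum, and (d) follows.
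\end{proof}

\end{document}
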